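\documentclass[10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{propos}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\mathrm k}
\newcommand{\pp}{\mathbf p}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Irreducible fibres of word maps on special linear groups of degree at least 64}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 64$, we show that the word map $\SL_n(\CC)^r\to\SL_n(\CC)$ of every word that is not a proper power has irreducible general fibre. The bound depends neither on the word nor on $r$.
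\end{abstract}

\maketitle

\section{Introduction}

An element $w$ of the free group of rank $r$ defines a word map $G^r\to G$ on every group $G$. The geometric study of these maps goes back to A. Borel, who proved in \cite{Bo} that the map is dominant whenever $w\neq1$ and $G$ is a connected semisimple algebraic group. The next invariant of a dominant map is the number of irreducible components of its general fibre. For a proper power this number is greater than one, because a general element of $G$ has several roots. The basic question is whether, on a given simply connected group, this is the only obstruction.

The question governs the distribution of word values in finite groups. M. Larsen, A. Shalev and P. H. Tiep showed in \cite{LST} that a word is almost uniformly distributed on the finite simple groups of Lie type of bounded rank exactly when its generic fibres on the corresponding simply connected groups are geometrically irreducible. We refer to \cite{BG} for a survey of this circle of problems.

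Irreducibility is known for several classes of words. Larsen and Shalev proved it for a product of two nontrivial words in disjoint sets of variables \cite{LS}. It holds for words whose image in $\mathbb Z^r$ is primitive \cite{LST}, and for most words in a probabilistic sense \cite{La}. For $\SL_2$, T. Bandman and B. Kunyavskii related equidistribution to indecomposability of the trace polynomial \cite{BK}. We know of no published result that covers all non-powers on a fixed group $\SL_n$.

\bigskip

In this paper we answer the question for all but finitely many special linear groups.

\bigskip

{\bf Theorem 1.} {\it Let $w$ be an element of the free group of rank $r$ that is not a proper power, and let $n\ge 64$. Then the general fibre of the word map $w\colon\SL_n(\CC)^r\to\SL_n(\CC)$ is irreducible.}

\bigskip

The point of the theorem is that $n$ is fixed and $w$ is arbitrary. The word may be very long compared with $n$, and it may lie so deep in the derived series that it is trivial on every solvable subgroup of $\SL_n(\CC)$. The constant $64$ is what our method gives, and we make no claim for smaller $n$.

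Let us describe the argument. We have to show that a polynomial function $h$ of $r$ matrices which is algebraic over the coefficients of the characteristic polynomial of $w$ is a polynomial in these coefficients. We expand $h$ in a Taylor series with respect to the coefficients, at each point of a suitable polynomial curve of reducible representations. If the series exists along the whole curve, and its radius of convergence grows like a positive power of the parameter, then Liouville's theorem forces it to terminate. This is an elementary instance of the principle of H. Hironaka and H. Matsumura \cite{HM} on formal functions along a positively embedded subvariety. It takes care of all coefficients except the first six and the last six. Those are equivalent to traces of powers of $w$, which are additive under direct sums, and we treat them by an additive version of the argument of Larsen and Shalev for disjoint words.

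The difficulty is that the curve may meet singular points of the word map, about which we know nothing. We show that such a point becomes nonsingular after an extension by a representation of bounded dimension (we call this step `smoothing'). This rests on a linear independence property of the eigenvectors of the cyclic permutations of $w$. It already holds in dimension $12$, and it is the only place where we use that $w$ is not a power.

Section 2 fixes the notation. In Section 3 we state the key lemma, which provides the curve, and derive Theorem 1 from it. Section 4 defines the curve and splits the proof of the key lemma into two steps, which are carried out in Sections 5--7. In Section 8 we deduce that non-powers are almost uniformly distributed on $\SL_n(\mathbb F_q)$ and $\SU_n(\mathbb F_q)$ in large characteristic.

\section{Preliminaries}

Let $F$ be the free group on a finite set of generators, and let $\Sigma$ be the set of {\it letters}, that is, of generators and their inverses. We write $\bar s=s^{-1}$ for $s\in\Sigma$. We fix a cyclically reduced word
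$$w=s_1s_2\cdots s_L,\qquad L\ge1,$$
that is not a proper power, and put $w_j=s_1\cdots s_j$ for $0\le j\le L$.

Let $X_n=\Hom(F,\SL_n(\CC))$. Let $A_n$ be the affine space of monic polynomials of degree $n$ in $T$ with constant term $(-1)^n$, and let
$$\chi\colon X_n\to A_n,\qquad \chi(\rho)=\det(T-\rho(w)).$$
A property holds for a {\it general} point of an irreducible variety if it holds on a nonempty Zariski open set. A point is {\it generic} over a subfield $\kk\subset\CC$ if it lies in no proper closed subvariety defined over $\kk$.

The following standard facts will be used repeatedly.

\begin{enumerate}
\item (Borel \cite{Bo}) The word map $X_n\to\SL_n(\CC)$ is dominant. Hence $\chi$ is dominant.
\item Let $X\to A$ be a dominant morphism from a smooth irreducible affine variety to an affine space. Let $Y$ be the normalization of $A$ in the algebraic closure of $\CC(A)$ in $\CC(X)$. Then the morphism factors through the finite map $Y\to A$, which we call its {\it Stein cover}. The general fibre of $X\to A$ is irreducible if and only if $Y=A$.
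\item (Bertini--Noether) Consider a polynomial whose coefficients are polynomials in parameters $u$. If it is irreducible over $\overline{\CC(u)}$, then it is irreducible for a general value of $u$.
\item Every element of $\SL_n(\CC)$ is a limit of cyclic matrices with the same characteristic polynomial. The characteristic polynomial map $\SL_n(\CC)\to A_n$ is a submersion at every cyclic matrix.
\item Let $\Lambda$ be a holomorphic map from a ball around $0$ in $\CC^m$ to $\CC^m$, with $\Lambda(0)=0$ and $|\Lambda|\le C$. Suppose that $\|d\Lambda(0)^{-1}\|\le 1/d$ with $0<d\le1$. Then $\Lambda$ has a holomorphic right inverse fixing $0$ on the ball of radius $cd^2$, where $c>0$ depends only on $C$ and on the original ball. This is the contraction proof of the inverse function theorem, combined with Cauchy's estimates.
\end{enumerate}

A {\it cocycle} with values in an $F$-module is a map $c$ satisfying $c(gh)=c(g)+g\cdot c(h)$. Its values on the generators can be chosen freely and determine it. Write $s_j=a_j^{\epsilon_j}$, where $a_j$ is a generator and $\epsilon_j=\pm1$. Put $g_j=w_{j-1}$ if $\epsilon_j=1$, and $g_j=w_j$ if $\epsilon_j=-1$. Then we have Fox's formula
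\begin{equation}\label{fox}
c(w)=\sum_{j=1}^L\epsilon_j\, g_j\cdot c(a_j).
\end{equation}
Let $\rho$ be a representation on $V$, and let $F$ act on $\End(V)$ by conjugation. If $\rho$ is deformed by $a\mapsto\exp(tc(a))\rho(a)$ on the generators, then the derivative of the value of $w$ is $c(w)\rho(w)$.

\begin{definition}
For $\rho\in\Hom(F,\SL(V))$, let $K(\rho)$ be the space of all $Z\in\End(V)$ such that $\tr(Zc(w))=0$ for every cocycle $c$ with values in $\mathfrak{sl}(V)$. We call $\rho$ {\it submersive} if $K(\rho)$ consists of scalars, that is, if the word map is a submersion at $\rho$.
\end{definition}

Taking coboundaries for $c$, we see that the elements of $K(\rho)$ commute with $\rho(w)$. By Borel's theorem and generic smoothness, a general $\rho\in X_n$ is submersive.

Finally, fix pairwise non-proportional nonzero vectors $v_s\in\CC^2$, $s\in\Sigma$. Let $e_s$ be the projection onto $\CC v_s$ along $\CC v_{\bar s}$, so that $e_s+e_{\bar s}=1$. We have $e_s=v_sf_s$ for a covector $f_s$, and $f_s(v_{s'})=0$ only if $s'=\bar s$. Since $w$ is cyclically reduced, the numbers
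$$\gamma=\tr(e_{s_1}\cdots e_{s_L}),\qquad \gamma'=\tr(e_{\bar s_L}\cdots e_{\bar s_1})$$
are nonzero.

\section{Main result}

\begin{theorem}\label{main}
Let $w$ be an element of the free group of rank $r$ that is not a proper power, and let $n\ge 64$. Then the general fibre of the word map $w\colon\SL_n(\CC)^r\to\SL_n(\CC)$ is irreducible.
\end{theorem}

We divide the coordinates on $A_n$, $n\ge13$, into two groups. Put
$$\pp\colon X_n\to\CC^{12},\qquad \pp(\rho)=\big(\tr\rho(w)^j\big)_{1\le|j|\le6}.$$
By Newton's identities, these twelve power sums of the roots differ by a polynomial change of variables from the coefficients of $T^j$ and $T^{n-j}$, $1\le j\le6$. Together with the coefficients of $T^7,\dots,T^{n-7}$, they form a coordinate system on $A_n$. In particular, $\pp$ is dominant. Note also that $\pp(\rho\oplus\rho')=\pp(\rho)+\pp(\rho')$.

We say that $\rho'$ {\it degenerates} to $\rho$ if $\rho$ lies in the closure of the conjugacy class of $\rho'$. For example, a block triangular representation degenerates to the sum of its diagonal blocks. Here is the key lemma.

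\begin{lemma}\label{key}
Let $n\ge64$, and let $\mathcal U\subset\CC^{12}$ be a nonempty Zariski open set. There exist a morphism $\CC\to X_n$, $z\mapsto\rho_z$, and a constant $c>0$ with the following properties.
\begin{enumerate}
\item $\pp(\rho_0)\in\mathcal U$.
\item For every $z\in\CC$, some submersive representation degenerates to $\rho_z$.
\item For every $z$ of sufficiently large modulus, there is a holomorphic map $t\mapsto\rho_{z,t}\in X_n$ on the polydisc $\{|t_j|<c|z|^L,\ 7\le j\le n-7\}$ such that $\rho_{z,0}$ degenerates to $\rho_z$ and
$$\chi(\rho_{z,t})=\chi(\rho_z)+\sum_{j=7}^{n-7}t_jT^j.$$
\end{enumerate}
\end{lemma}

We postpone its proof and first derive the theorem. This requires two facts about Stein covers.

\begin{lemma}\label{etale}
Let $\pi\colon Y\to A_n$ be the Stein cover of $\chi$. If $\rho'$ degenerates to $\rho$, then $\rho$ and $\rho'$ have the same image in $Y$. If $\rho$ is submersive, then $\pi$ is a local isomorphism at the image of $\rho$.
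\end{lemma}

\begin{proof}
The closure of a conjugacy class is connected, and $\chi$ is constant on it. Since the fibres of $\pi$ are finite, the first assertion follows.

Let $\rho$ be submersive, with image $y\in Y$. The word map has a local section through $\rho$. Hence there are representations $\rho''$ arbitrarily close to $\rho$ such that $\rho''(w)$ is cyclic and $\chi(\rho'')=\chi(\rho)$. If $\rho''$ is close enough to $\rho$, then it maps to $y$, and $\chi$ is a submersion at $\rho''$. Thus $\pi$ has a local holomorphic section through $y$. The image of this section is an analytic germ of dimension $\dim Y$. As $Y$ is normal, its analytic germ at $y$ is irreducible, and so it coincides with this image.
\end{proof}

\begin{lemma}\label{low}
For $n\ge26$, the Stein cover of $\pp\colon X_n\to\CC^{12}$ is trivial.
\end{lemma}

\begin{proof}
Denote this cover by $Y'_n$. The cover $Y'_{13}$ is \'etale outside a proper closed subset $B\subset\CC^{12}$. Fix $\rho'\in X_{n-13}$. The map $X_{13}\to Y'_n$ induced by $\rho\mapsto\rho\oplus\rho'$ lies over $\rho\mapsto\pp(\rho)+\pp(\rho')$, so it is dominant. Therefore $Y'_n$ is an intermediate cover of the translate of $Y'_{13}$ by $\pp(\rho')$, and it is \'etale outside $B+\pp(\rho')$.

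Since $\pp$ is dominant on $X_{n-13}$, no point lies in all these translates of $B$. Hence $Y'_n$ is a connected finite \'etale cover of $\CC^{12}$, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g\in\SL_n(\CC)$ have distinct eigenvalues, characteristic polynomial $f$ and centralizer $D$. Then $\chi^{-1}(f)\cong\SL_n\times^Dw^{-1}(g)$. Since $D$ is connected, $\chi^{-1}(f)$ and $w^{-1}(g)$ have the same number of irreducible components. It is therefore enough to show that the Stein cover $\pi\colon Y\to A_n$ of $\chi$ is trivial. Conjugating $w$ does not change $\chi$, so there is no loss in assuming that $w$ is cyclically reduced.

Let $h$ be a regular function on $Y$, and let $M$ be its minimal polynomial over $\CC(A_n)$. It is monic, with coefficients in $\CC[A_n]$. Write $u$ for the twelve power sums. By Lemma \ref{low}, the field $\CC(u)$ is algebraically closed in $\CC(A_n)(h)$. Hence $M$, regarded as a polynomial in its own variable and in the remaining $n-13$ coordinates, is irreducible over $\overline{\CC(u)}$. It stays irreducible when $u$ is specialized to any point of some nonempty open set $\mathcal U$. Apply Lemma \ref{key} to this set.

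Let $y(z)\in Y$ be the image of $\rho_z$. By Lemma \ref{etale}, $\pi$ is a local isomorphism at every $y(z)$. The map $(z,t)\mapsto\chi(\rho_z)+\sum t_jT^j$ therefore lifts to $Y$ on a neighbourhood of $\CC\times\{0\}$, with $(z,0)\mapsto y(z)$. Composing the lift with $h$, we obtain a holomorphic function
$$H(z,t)=\sum_\alpha H_\alpha(z)t^\alpha,$$
whose Taylor coefficients $H_\alpha$ are entire.

For large $|z|$, the image of $\rho_{z,t}$ in $Y$ is a lift of the same map through the same point $y(z)$. Hence $H(z,\cdot)$ extends to the polydisc of radius $c|z|^L$. On this polydisc it is a root of the monic polynomial $M$, so $|H|\le C|z|^m$, with $C$ and $m$ independent of $z$. Cauchy's estimates give
$$|H_\alpha(z)|\le Cc^{-|\alpha|}|z|^{m-L|\alpha|}$$
for large $|z|$. By Liouville's theorem, $H_\alpha=0$ whenever $L|\alpha|>m$.

Thus $H(0,t)$ is a polynomial in $t$. The specialization of $M$ at $u=\pp(\rho_0)\in\mathcal U$ is irreducible and has a polynomial root, so $M$ has degree one. We conclude that $h\in\CC[A_n]$.
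\end{proof}

\section{An outline of the proof of Lemma \ref{key}}\label{outline}

For $z\in\CC$, define $\sigma(z)\in X_2$ by letting each generator $a$ act by the matrix $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in the basis $v_a,v_{\bar a}$. For every letter $s$, the difference $\sigma(z)(s)-ze_s$ is independent of $z$. Hence $\tau(z)=\tr\sigma(z)(w)$ is a polynomial of degree $L$ with leading coefficient $\gamma$. For $i=1,\dots,7$, put
$$\sigma_i(z)=\sigma(iz+b_i),\qquad \tau_i(z)=\tau(iz+b_i).$$
The polynomials $\tau_i$ have distinct leading coefficients $\gamma i^L$. We choose the constants $b_i$ so that the following holds:
\begin{equation}\label{position}
\text{for every $z$, no three of the $\tau_i(z)$ coincide, and no two have the common value $2$ or $-2$.}
\end{equation}
This can be done by induction. There are finitely many $z$ at which two of $\tau_1,\dots,\tau_{i-1}$ agree or one of them equals $\pm2$. It suffices to choose $b_i$ so that, at each of these points, $\tau_i$ differs from all of $\tau_1,\dots,\tau_{i-1}$.

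Let $\kk\subset\CC$ be a countable algebraically closed field over which the $v_s$, the $b_i$, the set $\mathcal U$ and the open set of Lemma \ref{order} below (for $N=n-38$) are defined. Choose a pair $(Q,P)\in X_{24}\times X_{n-38}$ generic over $\kk$, and note that $n-38\ge26$. Our curve is
$$\rho_z=\sigma_1(z)\oplus\dots\oplus\sigma_7(z)\oplus Q\oplus P.$$
Since $P$ is generic over $\kk(Q)$, so is $\pp(P)$. Hence $\pp(\rho_0)\in\mathcal U$, which is property (1). The other two properties are proved separately.

\begin{enumerate}
\item[Step I:] \underline{{\bf Smoothing.}} For each $z$ we find a submersive block triangular representation with the same diagonal blocks as $\rho_z$. The obstructions to submersivity lie in spaces of dimension at most $4$, and each obstruction can be removed by an extension of dimension $12$. The necessary representations are constructed in Section \ref{eigen}, and the step is completed in Section \ref{smoothing}.

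\item[Step II:] \underline{{\bf Estimates at infinity.}} For large $z$ we show that the eigenvalues of $w$ can be moved by arbitrary relative amounts of order $|z|^{-6L}$, provided that their product stays equal to $1$. On the other hand, adding $\sum t_jT^j$ to $\chi(\rho_z)$ changes its roots by relative amounts $O(|t||z|^{-7L})$. This is why seven blocks $\sigma_i$ are needed. The details are in Section \ref{infinity}.
\end{enumerate}

\section{Eigenvectors along a word}\label{eigen}

We begin by treating the letters as independent variables. For a family $N=(N_s)_{s\in\Sigma}$ of invertible matrices, put $N(w_j)=N_{s_1}\cdots N_{s_j}$. If $\psi$ is a right and $\varphi$ a left eigenvector of $N(w)$, we write
$$\psi_j=N(w_j)^{-1}\psi,\qquad \varphi_j=\varphi N(w_j),\qquad 0\le j<L.$$
The same notation applies to a representation of $F$. Let $\mathcal N_k\subset\GL_k(\CC)^\Sigma$ be the variety of families in which all the $N_s$ have the same determinant. It is smooth and irreducible.

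The proof of the next lemma uses a mechanism familiar from Floquet theory: a nonzero Fourier coefficient joins two branches of the spectrum (compare \cite{Ko}).

\begin{lemma}\label{two}
Let $(c_j)$ and $(c'_j)$ be nonzero vectors of $\CC^L$. There is $N\in\mathcal N_2$ such that $1$ is a simple eigenvalue of $N(w)$, and the corresponding eigenvectors satisfy $\sum c_j\psi_j\neq0$ and $\sum c'_j\varphi_j\neq0$.
\end{lemma}

\begin{proof}
Consider the hypersurface $\mathcal Z=\{\det(N(w)-1)=0\}$ in $\mathcal N_2$. Let $\mu_L$ be the group of $L$-th roots of unity. For $\zeta\in\mu_L$, the constant families $N_s=\diag(\zeta,t)$ with $t^L\neq1$ form a connected curve of smooth points of $\mathcal Z$. This curve lies in a unique irreducible component $\mathcal Z_\zeta$. The component is closed and invariant under conjugation, so it contains $\diag(\zeta,t)$ and $\diag(t,\zeta)$ for all $t\neq0$.

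We claim that $\mathcal Z_\zeta$ does not depend on $\zeta$. For $s\in\Sigma$ and $\delta\in\mu_L$, put
$$\kappa_s(\delta)=\sum_{j\colon s_j=s}\delta^{j-1}.$$
Suppose that $\kappa=\kappa_s(\zeta/\zeta')\neq0$. Deform the constant family $\diag(\zeta,\zeta')$ by replacing every matrix with $\diag(\zeta e^\alpha,\zeta'e^\beta)$, and then multiplying $N_s$ on the left by $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$. Up to terms of second order,
$$N(w)-1=\begin{pmatrix}L\alpha&\kappa b\\ \bar\kappa c&L\beta\end{pmatrix}.$$
Thus the Taylor series of the equation of $\mathcal Z$ at $\diag(\zeta,\zeta')$ starts with a quadratic form of rank at least $4$. The quadratic part of a product of two non-units has rank at most $2$. Hence only one component of $\mathcal Z$ passes through this point, and $\mathcal Z_\zeta=\mathcal Z_{\zeta'}$.

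The elements $\delta$ with $\kappa_s(\delta)\neq0$ for some $s$ generate $\mu_L$. Otherwise they would all lie in $\mu_d$ for a proper divisor $d$ of $L$. By Fourier inversion the sequence $s_1,\dots,s_L$ would then have period $d$, and $w$ would be a proper power. This proves the claim.

Consider the open subset of the common component on which the eigenvalue $1$ is simple. Each of the two required inequalities is a Zariski open condition there. At $\diag(\zeta,t)$ we have $\psi_j=\zeta^{-j}\psi$ and $\varphi_j=\zeta^j\varphi$. By Fourier inversion, each inequality holds for some $\zeta$. By irreducibility, they hold simultaneously at some point.
\end{proof}

\begin{lemma}\label{three}
Let $(A_{jk})_{0\le j,k<L}$ be a nonzero matrix. There is $N\in\mathcal N_3$ such that $\ker(N(w)-1)$ is one-dimensional, and the corresponding eigenvectors satisfy $\sum A_{jk}\,\psi_k\otimes\varphi_j\neq0$.
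\end{lemma}

\begin{proof}
Choose $\zeta\in\mu_L$ such that the numbers $c_k=\sum_jA_{jk}\zeta^j$ are not all zero. Lemma \ref{two} gives $N'\in\mathcal N_2$ with eigenvectors $\psi'$, $\varphi'$ such that
$$\sum_kc_k\psi'_k\neq0,\qquad \ell:=\sum_{j\colon s_j=s_1}\zeta^{-j}\varphi'_{j-1}\neq0.$$
Choose $b\in\CC^2$ with $\ell(b)\neq0$, and put
$$N_s=\begin{pmatrix}N'_s&b_s\\0&\zeta\end{pmatrix},\qquad b_{s_1}=b,\quad b_s=0\ \text{ for }s\neq s_1.$$
The value of $\varphi'$ on the upper right block of $N(w)$ is $\ell(b)$, so this block is not in the image of $N'(w)-1$. Hence $\ker(N(w)-1)$ is spanned by $\psi=(\psi',0)$, and the left eigenvector is $\varphi=(0,1)$. We get $\psi_k=(\psi'_k,0)$ and $\varphi_j=\zeta^j\varphi$. The sum in question equals $\big(\sum c_k\psi_k\big)\otimes\varphi\neq0$.
\end{proof}

We now pass to representations of $F$ by means of a Schottky degeneration. A tensor factor of dimension two brings the large eigenvalue back to a prescribed value.

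\begin{propos}\label{indep}
Let $S\subset\CC^\times$ be a finite set, let $\lambda\in S$, and let $(A_{jk})_{0\le j,k<L}$ be a nonzero matrix. There is $R\in X_{12}$ such that $\lambda$ is a simple eigenvalue of $R(w)$, no other eigenvalue of $R(w)$ lies in $S$, and the eigenvectors $\Psi$, $\Phi$ for $\lambda$ satisfy $\sum A_{jk}\,\Psi_k\otimes\Phi_j\neq0$.
\end{propos}

\begin{proof}
Let $N\in\mathcal N_3$ be a family for which $\ker(N(w)-1)$ is one-dimensional, with eigenvectors $\psi$ and $\varphi$. We will specify $N$ at the end. For $\ve\neq0$, the formula
$$s\mapsto\ve^{-1}e_s\otimes N_s+\ve\,e_{\bar s}\otimes N_{\bar s}^{-1}$$
defines an element of $X_6$. Indeed, the matrices assigned to $s$ and $\bar s$ are mutually inverse and have determinant $1$. Perturbing these representations, we obtain, for a sequence $\ve\to0$, elements $B_\ve\in X_6$ with
$$\ve B_\ve(s)\to e_s\otimes N_s\qquad(s\in\Sigma).$$
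By Borel's theorem we may require the eigenvalues $\nu_1,\dots,\nu_6$ of each $B_\ve(w)$ to satisfy
\begin{equation}\label{nonres}
\lambda\nu_i/\nu_{i'}\notin S\quad(i\neq i'),\qquad \nu_i\nu_{i'}/\lambda\notin S\quad(\text{all }i,i').
\end{equation}

The matrices $\ve^LB_\ve(w)$ converge to $e_{s_1}\cdots e_{s_L}\otimes N(w)$. The right and left eigenspaces of this limit for the eigenvalue $\gamma$ are spanned by $v_{s_1}\otimes\psi$ and $f_{s_L}\otimes\varphi$. Hence $B_\ve(w)$ has an eigenvalue $\nu$ with $\ve^L\nu\to\gamma$. After rescaling and passing to a subsequence, its eigenvectors $\psi^\ve$, $\varphi^\ve$ converge to these two vectors. Using $B_\ve(w_j)^{-1}\psi^\ve=\nu^{-1}B_\ve(s_{j+1}\cdots s_L)\psi^\ve$, we find
$$\ve^{-j}\psi^\ve_j\to\gamma^{-1}e_{s_{j+1}}\cdots e_{s_L}v_{s_1}\otimes\psi_j,\qquad
\ve^{j}\varphi^\ve_j\to f_{s_L}e_{s_1}\cdots e_{s_j}\otimes\varphi_j.$$

Next define $C_\eta\in X_2$ by $C_\eta(s)=\eta^{-1}e_s+\eta e_{\bar s}$. For small $\eta$, the large eigenvalue of $C_\eta(w)^{-1}$ is $\eta^{-L}g(\eta)$, where $g$ is holomorphic and $g(0)=\gamma'$. Thus $C_\eta(w)$ has the eigenvalue $\eta^L/g(\eta)$, with eigenvectors $\tilde\psi\to v_{\bar s_L}$ and $\tilde\varphi\to f_{\bar s_1}$. As $\eta\to0$,
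$$\eta^j\tilde\psi_j\to e_{\bar s_j}\cdots e_{\bar s_1}v_{\bar s_L},\qquad
\eta^{-j}\tilde\varphi_j\to(\gamma')^{-1}f_{\bar s_1}e_{\bar s_L}\cdots e_{\bar s_{j+1}}.$$
The four limits displayed above are nonzero, because $w$ is cyclically reduced.

Fix $\theta$ with $\theta^L=\lambda\gamma'/\gamma$. By Rouch\'e's theorem, the equation $(\eta/\ve)^L\ve^L\nu=\lambda g(\eta)$ has solutions $\eta=\eta(\ve)$ with $\eta/\ve\to\theta$. Put $R=C_\eta\otimes B_\ve$. The eigenvalues of $R(w)$ are $\lambda\nu_i/\nu$ and $\nu\nu_i/\lambda$. By \eqref{nonres}, the eigenvalue $\lambda$ is simple and no other eigenvalue lies in $S$.

For the eigenvectors $\Psi=\tilde\psi\otimes\psi^\ve$ and $\Phi=\tilde\varphi\otimes\varphi^\ve$ we get
$$\Psi_j\to d_j\otimes\psi_j,\qquad \Phi_j\to d'_j\otimes\varphi_j,$$
where the vectors $d_j$ and the covectors $d'_j$ of $\CC^4$ are nonzero and do not depend on $N$. Choose a covector $\ell$ and a vector $v$ such that all $\ell(d_j)$ and $d'_j(v)$ are nonzero. Now let $N$ be given by Lemma \ref{three} for the matrix $A_{jk}\,d'_j(v)\,\ell(d_k)$. Then $\sum A_{jk}\Psi_k\otimes\Phi_j$ has a nonzero limit, and any sufficiently small $\ve$ will do.
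\end{proof}

\section{Smoothing}\label{smoothing}

Let $\rho$ and $R$ be representations of $F$ on $V$ and $U$. We call them {\it disjoint} if $\rho(w)$ and $R(w)$ have no common eigenvalue. Let $x$ and $y$ be cocycles with values in $\Hom(U,V)$ and $\Hom(V,U)$ respectively. When the representations vary, we keep the values of $x$ and $y$ on the generators fixed. The cocycle $x$ defines an extension
$$E_x(g)=\begin{pmatrix}1&x(g)\\0&1\end{pmatrix}\begin{pmatrix}\rho(g)&0\\0&R(g)\end{pmatrix}.$$
If $\rho$ and $R$ are disjoint, then $1-w$ is invertible on $\Hom(U,V)$, and we put
\begin{equation}\label{omega}
\Gamma=(1-w)^{-1}x(w),\qquad
\Omega(x,y)=\sum_{j=1}^L\epsilon_j\,x(g_j)\circ\big(g_j\cdot y(a_j)\big)-\Gamma\circ y(w)\in\End(V).
\end{equation}
The graph $\{(\Gamma u,u)\}$ is the complement to $V$ that is invariant under $E_x(w)$.

The operator $\Omega$ computes the effect of a lower triangular deformation of $E_x$. Namely, let $c_y$ be the cocycle for $E_x$ with values $\left(\begin{smallmatrix}0&0\\y(a)&0\end{smallmatrix}\right)$ on the generators. For $Z\in\End(V)$, let $\widetilde Z=\left(\begin{smallmatrix}Z&-Z\Gamma\\0&0\end{smallmatrix}\right)$ be its extension by zero on the graph of $\Gamma$. The first block column of $g\cdot c_y(a)$ has the entries $x(g)\circ(g\cdot y(a))$ and $g\cdot y(a)$. Hence \eqref{fox} gives
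\begin{equation}\label{pairing}
\tr\big(\widetilde Z\,c_y(w)\big)=\tr\big(Z\,\Omega(x,y)\big).
\end{equation}
We will show that this number is nonzero by finding a pole of it.

\begin{lemma}\label{pole}
Let $Z\in\End(V)$, and suppose that $Z(t-\rho(w))^{-1}$ has a pole at $t=\lambda$ with leading coefficient $Z_\lambda$. Let $R\in X_N$, $N\ge2$, be such that $\lambda$ is a simple eigenvalue of $R(w)$, with eigenvectors $\Psi$ and $\Phi$, and is the only common eigenvalue of $R(w)$ and $\rho(w)$. If
$$\Phi\,y(w)\,Z_\lambda\,x(w)\,\Psi\neq0,$$
then $\tr(Z\Omega(x,y))\neq0$ for some $R'\in X_N$ disjoint from $\rho$.
\end{lemma}

\begin{proof}
Near $R$, the eigenvalue $\lambda$ continues to a holomorphic function $t$, which is nonconstant by Borel's theorem. Let $\Pi$ be its spectral projection, and let $R'\to R$ with $t\neq\lambda$. The sum in \eqref{omega} and the operator $\Gamma(1-\Pi)$ stay bounded, while
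$$\Gamma\Pi=t\,(t-\rho(w))^{-1}x(w)\Pi.$$
If the pole has order $m$, then $(t-\lambda)^m\tr(Z\Omega(x,y))$ tends to $-\lambda\,\Phi y(w)Z_\lambda x(w)\Psi/\Phi\Psi$, which is nonzero.
\end{proof}

\begin{lemma}\label{probe}
For every $\rho$ and every nonzero $Z\in\End(V)$, there are $R\in X_{12}$ disjoint from $\rho$ and cocycles $x$, $y$ such that $\tr(Z\Omega(x,y))\neq0$.
\end{lemma}

\begin{proof}
The rational function $Z(t-\rho(w))^{-1}$ is nonzero and vanishes at infinity, so it has a pole $\lambda$. Let $a=a_1$. Choose $\xi\in V$ and $\xi'\in V^*$ with $\xi'\rho(g_1)^{-1}Z_\lambda\rho(g_1)\xi\neq0$. For $\ell\in U^*$ and $v\in U$, put $x(a)=\xi\ell$ and $y(a)=v\xi'$, and let $x$, $y$ vanish on the other generators. By \eqref{fox},
$$\Phi y(w)Z_\lambda x(w)\Psi=\sum_{j,k\colon a_j=a_k=a}\epsilon_j\epsilon_k\,\big(\xi'\rho(g_j)^{-1}Z_\lambda\rho(g_k)\xi\big)\,\big(\Phi R(g_j)v\big)\,\big(\ell R(g_k)^{-1}\Psi\big).$$
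Since $w$ is cyclically reduced, the elements $g_j$ with $a_j=a$ are prefixes of $w$ whose lengths are distinct modulo $L$. The prefix $w_L=w$ acts on $\Psi$ and $\Phi$ by $\lambda$. Thus the right-hand side has the form $\sum A_{jk}\Phi_j(v)\ell(\Psi_k)$, where the matrix $A$ is nonzero and does not depend on $R$, $\ell$ or $v$.

Apply Proposition \ref{indep} with $S$ the spectrum of $\rho(w)$. It gives $R$ for which this expression is nonzero for suitable $\ell$ and $v$. Lemma \ref{pole} completes the proof.
\end{proof}

Now let $\rho=\rho^1\oplus\dots\oplus\rho^m$ be given as a direct sum of {\it blocks} $\rho^i\in\Hom(F,\SL(V_i))$, and let $\pi_i$ be the projection onto $V_i$. Put $K_{ii}=K(\rho^i)$. For $i\neq j$, let $K_{ij}$ be the space of maps $V_j\to V_i$ that commute with the action of $w$. Finally, put $K_i=\bigoplus_jK_{ij}\subset\End(V)$.

\begin{definition}
The {\it width} of $\rho$ is $\max_i\dim K_i$. We say that $R$ {\it separates} $\rho$ if $R$ is disjoint from $\rho$ and for each $i$ there is a cocycle $x$ with the following property: no nonzero $Z\in K_i$ satisfies $\tr(Z\Omega(x,y))=0$ for all $y$.
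\end{definition}

The property in question is a Zariski open condition on $(R,x)$. In particular, a general $x$ serves for all $i$ at once. The separating representations form an open subset of $X_N$, defined over any field of definition of the blocks. If the blocks are pairwise disjoint, then $R$ separates $\rho$ as soon as it separates each block.

\begin{lemma}\label{separate}
Let $N=24$ or $N\ge26$. If $\rho$ has width at most $2$, then a general $R\in X_N$ separates $\rho$. If $\rho$ has width at most $4$, then $R'\oplus R$ separates $\rho$ for a general $(R',R)\in X_{24}\times X_N$.
\end{lemma}

\begin{proof}
The varieties $X_N$ and $X_{24}\times X_N$ are irreducible, so it suffices to find an example for each $i$ separately. If $R$ is a direct sum and $y$ takes values in one summand, then $\Omega(x,y)$ is the operator attached to that summand alone. By Lemma \ref{probe}, adding a suitable summand of dimension $12$ therefore lowers the dimension of
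$$\{Z\in K_i\mid \tr(Z\Omega(x,y))=0\text{ for all }y\},$$
unless this space is already zero. Two summands suffice in the first case and four in the second. The remaining dimension $N-24$ is either zero or at least two. In the latter case we add a general element of $X_{N-24}$, which is disjoint from $\rho$ by Borel's theorem.
\end{proof}

\begin{lemma}\label{smooth}
If $R$ is submersive and separates $\rho$, then $E_x$ is submersive for a general $x$.
\end{lemma}

\begin{proof}
Let $Z'\in K(E_x)$. It commutes with $E_x(w)$, so it preserves $V$ and the graph of $\Gamma$. Pair $Z'$ with the cocycles whose values on the generators lie in $\mathfrak{sl}(U)$. This shows that the operator induced by $Z'$ on the quotient $U$ belongs to $K(R)$, and so it is a scalar. Subtracting this scalar, we may assume that $Z'=\widetilde Z$, where $Z\in\End(V)$ commutes with $\rho(w)$.

The cocycles whose values on the generators lie in $\mathfrak{sl}(V_i)$ show in the same way that $\pi_iZ\pi_i\in K(\rho^i)$. Hence $\pi_iZ\in K_i$. Since $\pi_i$ commutes with $\rho$, we have $\Omega(x,y\pi_i)=\Omega(x,y)\pi_i$. Applying \eqref{pairing} to the cocycle $y\pi_i$, we get $\tr(\pi_iZ\,\Omega(x,y))=0$ for all $y$. Thus $\pi_iZ=0$ for every $i$, and $Z=0$.
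\end{proof}

We return to the curve of Section \ref{outline} and prove property (2) of Lemma \ref{key}.

\begin{propos}\label{stepone}
For every $z\in\CC$, some submersive representation degenerates to $\rho_z$.
\end{propos}

\begin{proof}
Both $P$ and $Q$ are submersive, and $P$ separates $Q$ by Lemma \ref{separate}.

First let $z\in\kk$. The sum $\bigoplus_i\sigma_i(z)$ is defined over $\kk$ and has width at most $4$. Indeed, by \eqref{position}, either the $i$-th block is disjoint from all the others, or $\tau_i(z)\neq\pm2$ and it shares its eigenvalues with exactly one other block. In the first case $\dim K_i\le4$, and in the second case $\dim K_i\le2+2$. By Lemma \ref{separate}, $Q\oplus P$ separates this sum. By Lemma \ref{smooth}, there is a submersive extension with diagonal blocks $Q$ and $P$. After conjugation it is as close to $Q\oplus P$ as we wish, so we may assume that it also separates $\bigoplus_i\sigma_i(z)$. A second application of Lemma \ref{smooth} gives the required representation.

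Now let $z$ be transcendental over $\kk$. Then the $\tau_i(z)$ are distinct and different from $\pm2$, and $\tau_i'(z)\neq0$. Hence the $\sigma_i(z)$ are pairwise disjoint. They are also submersive, because the image of the differential contains the tangent plane of the conjugacy class and a vector that changes the trace. There are two cases.

Suppose that $z$ is algebraic over $\kk(Q)$. Then $P$ is generic over $\kk(z,Q)$. By Borel's theorem, any two eigenvalues of $Q(w)$ are algebraically independent over $\kk$. So at most one of them is algebraic over $\kk(z)$. It follows that $\bigoplus_i\sigma_i(z)\oplus Q$ has width at most $2$. Thus $P$ separates it, and Lemma \ref{smooth} applies. If $z$ is algebraic over $\kk(P)$, we argue in the same way with $P$ and $Q$ interchanged.

Suppose finally that $z$ is transcendental over both $\kk(P)$ and $\kk(Q)$. Then the blocks $\sigma_1(z),\dots,\sigma_7(z),Q$ are pairwise disjoint, and each has width $1$. Since $P$ is generic over $\kk(z)$ and over $\kk(Q)$, it separates each of them. Hence it separates their sum, and Lemma \ref{smooth} applies again.
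\end{proof}

\section{Estimates at infinity}\label{infinity}

It remains to prove property (3) of Lemma \ref{key}. We first bound the rate at which $\tr\Omega$ can decay along $\sigma(z)$.

\begin{lemma}\label{order}
Let $N\ge3$. For every $R$ in a nonempty Zariski open subset of $X_N$, one can choose the values of $x$ and $y$ on the generators so that the operator $\Omega_z$ attached to $\sigma(z)$ and $R$ satisfies
$$|\tr\Omega_z(x,y)|\ge c|z|^{-3L}$$
for some $c>0$ and all large $|z|$.
\end{lemma}

\begin{proof}
We begin by finding $R_3\in X_3$ for which $\tr\Omega_z(x,y)$ is not identically zero. Choose $z_0$ with $\tau(z_0)\neq\pm2$ and $\tau'(z_0)\neq0$. Near $z_0$, the matrix $\sigma(z)(w)$ has a simple eigenvalue $\lambda(z)$ with $\lambda'(z_0)\neq0$. Let $\Pi(z)$ be its spectral projection. Take $R_0=\sigma(z_0)\oplus1$, and let both $x$ and $y$ be the cocycle tangent to the curve $\sigma(z)$ at $z_0$, extended by zero. For the eigenvectors of $R_0(w)$ with eigenvalue $\lambda(z_0)$, we have
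$$\Phi\,y(w)\,\Pi(z_0)\,x(w)\,\Psi=\big(\lambda'(z_0)/\lambda(z_0)\big)^2\,\Phi\Psi\neq0.$$

By Borel's theorem there is $R_1\in X_3$, arbitrarily close to $R_0$, such that no two eigenvalues of $R_1(w)$ have product $1$. One of these eigenvalues equals $\lambda(z_1)$ for some $z_1$ close to $z_0$. It is the only common eigenvalue of $R_1(w)$ and $\sigma(z_1)(w)$, and the expression above stays nonzero by continuity. Lemma \ref{pole}, with $Z=1$, gives $R_3$ such that $\tr\Omega_{z_1}(x,y)\neq0$.

For any $R\in X_N$, the determinant of $1-w$ on $\Hom(U,\CC^2)$ equals
$$\prod_\mu\big(1-\tau(z)\mu^{-1}+\mu^{-2}\big),$$
where $\mu$ runs over the eigenvalues of $R(w)$. This is a polynomial in $z$ of degree $NL$ with the constant leading coefficient $(-\gamma)^N$, and it is a denominator of $\tr\Omega_z(x,y)$. Consequently the Laurent coefficients of $\tr\Omega_z(x,y)$ at $z=\infty$ are regular functions of $(R,x,y)$.

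For $R_3$ the denominator has degree $3L$, so the coefficient of $z^{-k}$ is nonzero for some $k\le3L$. Adding trivial summands to $R_3$, and extending $x$ and $y$ by zero, does not change $\Omega_z$. Hence this coefficient is a nonzero regular function for every $N\ge3$, and the lemma follows.
\end{proof}

\begin{propos}\label{steptwo}
The curve $\rho_z$ has property {\rm(3)} of Lemma \ref{key}.
\end{propos}

\begin{proof}
Let $V_1,\dots,V_7$ be the spaces of the $\sigma_i(z)$, let $V_8$ be the space of $Q$, and let $U$ be the space of $P$. For $i\le7$, Lemma \ref{order} gives cocycles $x_i$, $y_i$ between $V_i$ and $U$. Since $P$ separates $Q$, there are also cocycles $x_8$, $y_8$ with $\tr\Omega(x_8,y_8)\neq0$. Thus, for large $|z|$,
\begin{equation}\label{lower}
|\tr\Omega(x_i,y_i)|\ge c|z|^{-3L},\qquad 1\le i\le8.
\end{equation}
Let $E_z$ be the extension with diagonal blocks $\bigoplus_i\sigma_i(z)\oplus Q$ and $P$ defined by $x=(x_1,\dots,x_8)$. It degenerates to $\rho_z$. For $u$ in a small ball of $\CC^{n-1}$, define $E_{z,u}\in X_n$ on the generators by
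$$E_{z,u}(a)=\exp\Big(\sum_{k=1}^{n-1}u_kc_k(a)\Big)E_z(a),$$
where the tuples $c_k$ do not depend on $z$ and are as follows:
\begin{enumerate}
\item[(a)] for each $i\le7$, the tuple equal to $e_a-e_{\bar a}$ on $V_i$ and to zero elsewhere;
\item[(b)] $23$ tuples in $\mathfrak{sl}(V_8)$ and $n-39$ tuples in $\mathfrak{sl}(U)$ which give all first order variations of the characteristic polynomials of $Q(w)$ and $P(w)$;
\item[(c)] for each $i\le8$, the lower triangular tuple given by $y_i$.
\end{enumerate}

\medskip
{\it The eigenvalues are holomorphic at infinity.} Put $\ve=1/z$. For each letter $s$, the matrix $E_{z,u}(s)$ has degree one in $z$, with leading coefficient of rank $7$. Hence $\ve^LE_{z,u}(w)^{\pm1}$ is holomorphic in $(\ve,u)$. Every exterior power of $E_{z,u}(s)$ has degree at most $7$ in $z$, so $\ve^{7L}\chi(E_{z,u})$ is holomorphic as well. For $u=0$ we have
$$\chi(E_z)=\chi(\rho_z)=\chi(Q)\,\chi(P)\prod_{i=1}^7\big(T^2-\tau_i(z)T+1\big).$$
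Thus at $(\ve,u)=(0,0)$ the matrices $\ve^LE_{z,u}(w)^{\pm1}$ have the simple eigenvalues $\gamma i^L$. At the same point, the polynomial $\ve^{7L}\chi(E_{z,u})$ is a nonzero multiple of $T^7\chi(Q)\chi(P)$, whose nonzero roots are simple.

It follows that each eigenvalue $\nu_k(z,u)$ of $E_{z,u}(w)$ is the product of $z^L$, $1$ or $z^{-L}$ with a nonvanishing holomorphic function of $(\ve,u)$. Therefore
$$\Lambda_\ve(u)=\Big(\log\frac{\nu_k(z,u)}{\nu_k(z,0)}\Big)_{1\le k\le n}$$
is holomorphic near $(0,0)$. It takes values in the hyperplane of vectors with sum zero.

\medskip
{\it The differential of $\Lambda_\ve$.} For $i\le8$, let $\Theta_i$ be the sum of the coordinates of $\Lambda_\ve$ that belong to $V_i$. The directions (a) and (b) preserve the triangular form, so they do not change the $\Theta_i$. The $i$-th direction of type (a), with parameter $t$, multiplies the leading coefficient of every $\sigma_i(z)(s)$ by $e^t$. At $\ve=0$, the logarithm of the large eigenvalue of that block therefore has derivative $L$. Hence the directions (a) and (b) map isomorphically onto the subspace $\Theta_1=\dots=\Theta_8=0$, and the inverse stays bounded as $\ve\to0$.

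For large $|z|$, the spectral projection of $E_z(w)$ onto $V_i$ is $\widetilde{\pi_i}$. By \eqref{pairing}, the derivative of $\Theta_i$ in the direction $y_{i'}$ is $\tr\Omega(x_i,y_i)$ if $i'=i$, and zero otherwise. So $d\Lambda_\ve(0)$ is block triangular with bounded entries, and \eqref{lower} gives
$$\|d\Lambda_\ve(0)^{-1}\|=O(|z|^{3L}).$$
By fact (5) of Section 2, $\Lambda_\ve$ has a holomorphic right inverse fixing $0$ on a ball of radius $c_1|z|^{-6L}$, with $c_1>0$ independent of $z$.

\medskip
{\it The roots of the perturbed polynomial.} Let $f_t=\chi(\rho_z)+\sum_{j=7}^{n-7}t_jT^j$, and write $t=z^{7L}t'$. Since $7\le j\le n-7$, the coefficients of the three polynomials
$$z^{-nL}f_t(z^LT),\qquad z^{-7L}f_t(T),\qquad f_t(z^{-L}T)$$
are polynomials in $(\ve,t')$. At $(0,0)$ their nonzero roots are simple. They are, respectively, the numbers $\gamma i^L$, the eigenvalues of $Q(w)$ and $P(w)$, and the numbers $(\gamma i^L)^{-1}$. Hence the roots of $f_t$ are
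$$\nu_k(z,0)\exp\Delta_k(\ve,t'),\qquad 1\le k\le n,$$
where $\Delta$ is holomorphic near $(0,0)$ and vanishes for $t'=0$. In particular, $|\Delta|=O(|t'|)$. The constant term of $f_t$ does not depend on $t$, so $\sum_k\Delta_k=0$.

If $c_2>0$ is small and $|t_j|<c_2|z|^L$ for all $j$, then $|\Delta|<c_1|z|^{-6L}$. We can therefore solve $\Lambda_\ve(u)=\Delta$ by a holomorphic function $u(t)$ with $u(0)=0$. The representations $\rho_{z,t}=E_{z,u(t)}$ have the required properties.
\end{proof}

Propositions \ref{stepone} and \ref{steptwo} complete the proof of Lemma \ref{key}, and hence of Theorem \ref{main}.

\begin{remark}
The theorem determines the number of components for every nontrivial word. Write the word as $w^k$, where $w$ is not a proper power. A general element of $\SL_n(\CC)$ has exactly $k^{n-1}$ roots of order $k$, and the fibre of $w^k$ over it is the disjoint union of the fibres of $w$ over these roots. For $n\ge64$, the general fibre of $w^k$ therefore has exactly $k^{n-1}$ irreducible components.
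\end{remark}

\section{An application to finite groups}

For a finite group $G$ and a word $w$ in $r$ variables, let $\mathbb P_{w,G}(g)=|w^{-1}(g)|/|G|^r$ be the probability that $w$ takes the value $g$ on a random tuple. The passage from irreducibility to equidistribution below is the one used in \cite{LST}.

\begin{corollary}
Let $w$ be a word that is not a proper power, and let $n\ge64$. There are constants $p_0$ and $C$, depending on $w$ and $n$, with the following property. If $q$ is a power of a prime $p\ge p_0$, and $G$ is $\SL_n(\mathbb F_q)$ or $\SU_n(\mathbb F_q)$, then
$$\sum_{g\in G}\Big|\mathbb P_{w,G}(g)-\frac1{|G|}\Big|\le Cq^{-1/2}.$$
In particular, the values of $w$ make up a proportion at least $1-Cq^{-1/2}$ of $G$.
\end{corollary}

\begin{proof}
Consider the word map as a morphism of schemes over $\mathbb Z$. By Theorem \ref{main}, its generic fibre is geometrically irreducible of dimension $d=(r-1)(n^2-1)$. These properties of a fibre are constructible \cite[9.5.5 and 9.7.7]{EGA}. Hence they hold wherever a certain nonzero function $D\in\mathbb Z[\SL_n]$ does not vanish.

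For $p\ge p_0$, the reduction of $D$ is nonzero, and it vanishes on a proportion $O(q^{-1})$ of $G\subset\SL_n(\overline{\mathbb F}_p)$. For every other $g\in G$, the fibre over $g$ is a geometrically irreducible $\mathbb F_q$-variety of dimension $d$. It is defined by boundedly many equations of bounded degree, in the unitary case as well. By the Lang--Weil estimate \cite{LW}, it has $q^d(1+O(q^{-1/2}))$ points. Thus $\mathbb P_{w,G}(g)=(1+O(q^{-1/2}))/|G|$ for these $g$. The total probability of the remaining elements is then $O(q^{-1/2})$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} T. Bandman, B. Kunyavskii, {\it Criteria for equidistribution of solutions of word equations on $\SL(2)$}, J. Algebra {\bf 382} (2013), 282--302.

\bibitem{Bo} A. Borel, {\it On free subgroups of semisimple groups}, Enseign. Math. {\bf 29} (1983), 151--164.

\bibitem{BG} E. Breuillard, I. Glazer, {\it Word maps and random words}, arXiv:2502.00417.

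\bibitem{EGA} A. Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem{HM} H. Hironaka, H. Matsumura, {\it Formal functions and formal embeddings}, J. Math. Soc. Japan {\bf 20} (1968), 52--82.

\bibitem{Ko} W. Kohn, {\it Analytic properties of Bloch waves and Wannier functions}, Phys. Rev. {\bf 115} (1959), 809--821.

\bibitem{LW} S. Lang, A. Weil, {\it Number of points of varieties in finite fields}, Amer. J. Math. {\bf 76} (1954), 819--827.

\bibitem{La} M. Larsen, {\it Most words are geometrically almost uniform}, arXiv:1908.07287.

\bibitem{LS} M. Larsen, A. Shalev, {\it Word maps and Waring type problems}, J. Amer. Math. Soc. {\bf 22} (2009), 437--466.

\bibitem{LST} M. Larsen, A. Shalev, P. H. Tiep, {\it Probabilistic Waring problems for finite simple groups}, Ann. of Math. {\bf 190} (2019), 561--608.

\end{thebibliography}

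\end{document}
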